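\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\pr}{\mathbf P}
\newcommand{\Leb}{\mathcal L}
\newcommand{\W}{\mathsf W}
\newcommand{\Cost}{\mathsf C}
\newcommand{\Bd}{\mathsf B}
\newcommand{\md}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{Var}

\title{The Beardwood--Halton--Hammersley theorem\\ for bipartite matchings, allocations and tours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotic cost of the optimal matching between two samples of $n$ i.i.d.\ points in $\R^d$, when an edge costs the $p$-th power of its length. If the common law has absolutely continuous part $f$, the cost is equivalent to $\gamma\, n^{1-p/d}\int f^{1-p/d}$. This holds for $0<p<d/2$ under a moment condition, and for all $p>0$ in dimension $d\ge3$ when $f$ is bounded above and below on a Lipschitz domain. The same formula is proved for the transport from a sample to its law and for the bipartite travelling salesperson problem. This settles the conjecture of Barthe and Bordenave that the matching constants with and without boundary coincide, and its one-sample counterpart. Earlier proofs of these equalities were restricted to the quadratic cost. The method applies to stationary random measures with small enough charge fluctuations, a condition that amounts to hyperuniformity in the plane.
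\end{abstract}

\noindent\textsc{Keywords:} Optimal matching, optimal transport, bipartite travelling salesperson, boundary functional, random quantization, hyperuniformity.

\medskip
\noindent\textsc{MSC2020 Classification:} 60D05, 49Q22; 60G55, 90C27.

\section{Introduction}

A classical theorem of Beardwood, Halton and Hammersley \cite{BHH} says that the shortest tour through $n$ i.i.d.\ points with compactly supported density $f$ has length equivalent to a constant times $n^{1-1/d}\int f^{1-1/d}$. Its modern proof, which applies to many other problems \cite{Yuk}, cuts space into cubes. Solving the problem separately in each cube gives an upper bound. Letting points be attached to the boundary of their cube gives a lower bound. The two agree because, in a cube of side $L$ at unit intensity, only about $L^{d-1}$ points use the boundary, and they are cheap to reconnect.

This last step breaks down when red points have to be joined to blue points. The red points using the boundary might lie near one face, and the blue ones near the opposite face. Reconnecting them would then cost $L^{d-1}\cdot L$, which is the order of the whole matching.

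Consider edge costs $\|x-y\|^p$ with $d\ge3$ or $p<d/2$, so that the logarithmic correction of \cite{AKT} is absent. For uniform points in a cube, the rescaled matching cost converges \cite{DY,BM,BB,GT21}. A formula for general densities was stated for $p=1$ in \cite{DY}, but Barthe and Bordenave \cite{BB} found a gap in the lower bound. For $p<d/2$, they confined the rescaled cost between $\beta'\int f^{1-p/d}$ and $\beta\int f^{1-p/d}$, where $\beta$ is the constant of the cube and $\beta'$ that of the problem with boundary. The equality $\beta'=\beta$ has become known as their conjecture. Dereich, Scheutzow and Schottstedt \cite{DSS} met the same pair of constants for the transport from a sample to its law.

The equality was proved for $p=2$ by Goldman, Huesmann and Trevisan \cite{GHT} for one sample and $d\ge3$, and recently by Xu \cite{Xu} for two samples and $d\ge5$. Huesmann and Wachtel \cite{HW} showed, for all $p\ge1$, that the boundary constant is the optimal cost of an invariant coupling on the whole space. They record its equality with the constant of the cube as open, and expect it for sufficiently random measures.

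We prove this equality for every exponent in the above range, for every norm, and for one or two samples. We also prove it for the bipartite travelling salesperson problem, which is not a convex problem.

Our approach comes from the article of Lachi\`eze-Rey and Yogeshwaran \cite{LY}. They bound the transport cost in a large window through the low Fourier modes of the charge, and then pass from windows to an invariant coupling. We use the same principle to travel in the opposite direction. When an invariant solution is cut along the boundary of a window, it leaves a layer of unmatched charge. We arrange for the low Fourier modes of this layer to be small, and deduce that it can be removed at negligible cost.

\medskip
\noindent\textbf{Plan of the paper:} Section \ref{s:prelim} defines the problems. Section \ref{s:main} contains the results, an outline of the argument, a comparison with earlier work and examples. All proofs are in Section \ref{s:proofs}.

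\subsection{Preliminaries}\label{s:prelim}

Fix $p>0$ and a norm $\|\cdot\|$ on $\R^d$. We write $|x|$ for the Euclidean norm, $|m|$ for the mass of a non-negative measure $m$, $\Leb$ for the Lebesgue measure, and $Q_L=[0,L]^d$. Constants $C$ may depend on $d$, $p$, the norm and the laws involved. The symbols $O_P$ and $o_P$ refer to bounds in probability.

A measure $\pi$ on $\R^d\times\R^d$ has marginals $\pi_1,\pi_2$ and cost $c(\pi)=\int\|x-y\|^p\,\md\pi$. For measures $\mu,\nu$ of equal finite mass, $\W_p^p(\mu,\nu)$ is the least cost of a coupling. Masses are not normalised.

Suppose that $\mu$ consists of red points and $\nu$ of blue points. Points are labelled, so they may coincide. We encode a bipartite multigraph by the measure $\frac12\sum\delta_{(x,y)}$, where the sum runs over its edges. A \emph{tour} is a cycle that visits every point once, with alternating colours. With our encoding, it is a coupling of $\mu$ and $\nu$. We write $\Cost(\mu,\nu)$ for $\W_p^p(\mu,\nu)$ in transport problems, and for the least value of $c$ over tours in the tour problem.

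Let $X_i,Y_i$, $i\ge1$, be independent with law $\lambda$. We study three problems:
\begin{align*}
\text{(M) matching:}\quad &\Cost_n=\min_{s}\sum_{i\le n}\|X_i-Y_{s(i)}\|^p
 =\W_p^p\Big(\sum_{i\le n}\delta_{X_i},\sum_{i\le n}\delta_{Y_i}\Big),\\
\text{(A) allocation:}\quad &\Cost_n=\W_p^p\Big(\sum_{i\le n}\delta_{X_i},\,n\lambda\Big),\\
\text{(T) tour:}\quad &\Cost_n=\frac12\min_{s,t}\sum_{i\le n}
 \big(\|X_{s(i)}-Y_{t(i)}\|^p+\|X_{s(i+1)}-Y_{t(i)}\|^p\big).
\end{align*}
Here $s,t$ are permutations and $s(n+1)=s(1)$.

A \emph{partial solution} for $(\mu,\nu)$ is a measure $\pi$ with $\pi_1\le\mu$ and $\pi_2\le\nu$. Its \emph{defects} are
\[
\sigma^+=\mu-\pi_1,\qquad \sigma^-=\nu-\pi_2 .
\]
In the tour problem, $\pi$ must encode a multigraph, and $k(\pi)$ denotes its number of cycles. A double edge counts as a cycle.

For a cube $Q$ and $\theta>0$, the \emph{boundary functional} is
\[
\Bd_\theta(Q)=\min_\pi\Big\{c(\pi)+\theta\int\min_{z\in\partial Q}\|x-z\|^p\,(\sigma^++\sigma^-)(\md x)\Big\}.
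\]
The minimum is over partial solutions for $(\mu|_Q,\nu|_Q)$, without cycles in the tour problem. The usual choice is $\theta=1$ for $p\ge1$, and we abbreviate $\Bd=\Bd_{1/2}$. Restricting an optimal solution to disjoint cubes gives
\begin{equation}\label{e:super}
\Cost(\mu,\nu)\ge\sum_Q\Bd(Q),
\end{equation}
except in the tour problem when one cube contains all the points. In transport problems, $\Bd(Q_R)$ is a $CR^p$-Lipschitz function of $(\mu,\nu)$ for the total variation norm.

Now let $\mu,\nu$ be jointly stationary random measures of unit intensity. An \emph{invariant solution} is a random measure $\pi$ whose law is invariant under diagonal translations, and such that $(\pi_1,\pi_2)$ has the law of $(\mu,\nu)$. In the tour problem it must encode a graph without cycles, that is, a union of doubly infinite paths. We set
\[
\bar c(\pi)=\E\int_{Q_1\times\R^d}\|x-y\|^p\,\md\pi,\qquad
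\gamma(\mu,\nu)=\inf_\pi\bar c(\pi).
\]
The \emph{typical length} $\ell$ has law $\E\,\pi\{x\in Q_1,\ |x-y|\in\cdot\}$. By the mass transport principle, one may replace $x\in Q_1$ by $y\in Q_1$ here. If $p\ge1$ and $\bar c(\pi)<\infty$, the \emph{drift} of $\pi$ is
\[
v(\pi)=\E\int_{Q_1\times\R^d}(y-x)\,\md\pi .
\]
The \emph{Poisson model} consists of two independent unit Poisson processes in problems (M) and (T), and of a unit Poisson process and $\Leb$ in problem (A). We write $\gamma$ for its constant, which depends on the problem.

\section{Main results}\label{s:main}

Let $f$ be the density of the absolutely continuous part of $\lambda$, and put
\[
I(\lambda)=\int_{\{f>0\}}f(x)^{1-p/d}\,\md x .
\]

\begin{theorem}\label{t:main}
Let $p>0$, and assume that $d\ge3$ or $p<d/2$. For each of the problems \textup{(M)}, \textup{(A)} and \textup{(T)}, we have $0<\gamma<\infty$, and the following holds.
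\begin{enumerate}
\item For every probability measure $\lambda$, almost surely $\liminf_n n^{p/d-1}\Cost_n\ge\gamma I(\lambda)$.
\item We have
\[
n^{p/d-1}\,\Cost_n\longrightarrow\gamma\, I(\lambda)\quad\text{in }L^1
\]
in each of the following cases:
\begin{enumerate}
\item $p<d/2$, and $\lambda$ has a finite moment of some order $s>dp/(d-p)$;
\item $d\ge3$, and $\lambda=f\Leb|_\Omega$, where $\Omega$ is a bounded connected Lipschitz domain and $f$ is measurable and bounded between two positive constants on $\Omega$.
\end{enumerate}
The convergence is also almost sure if $p<d/2$ and $\lambda$ has bounded support.
\item In the Poisson model, $L^{-d}\,\E\Bd_\theta(Q_L)\to\gamma$ for every $\theta>0$.
\end{enumerate}
\end{theorem}

Item 2 for the uniform law on $Q_1$, together with item 3, gives $\beta=\gamma=\beta'$.

\begin{remark}
An assumption such as connectedness is needed in item 2 when $p>d/2$. If the support has two separated components, about $\sqrt n$ edges have to join them, and $\sqrt n\gg n^{1-p/d}$. The planar problem with $p\ge1$ has a different scaling and is not considered here; see \cite{AGGT}. Our proof uses the ergodic theorem and gives no rate of convergence.
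\end{remark}

\paragraph{Proof ideas.}
The lower bound follows from \eqref{e:super} and compactness. The main task is to turn an invariant solution into a solution in $Q_L$, at an extra cost $o(L^d)$. For $p\ge1$, this takes three steps.

First, we restrict an ergodic invariant solution to $Q_L$. The defects have mass of order $L^{d-1}$. They cannot pile up, because a pile would force long edges. Indeed, finiteness of the $p$-cost is exactly what bounds their surface density in $L^p$. As a result, only finitely many Fourier modes of $\sigma^+-\sigma^-$ matter.

Second, the ergodic theorem identifies these modes with those of the flux of the drift $v$ through the boundary. If $v\neq0$, we alternate the solution with its mirror image in slabs parallel to $v$. No macroscopic charge appears between the slabs, and the charge on $\partial Q_L$ oscillates. This step uses no convexity, which is why it applies to tours.

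Third, we carry the remaining charge through the bulk, using a small fraction of every point as a relay. For tours, we round the result to a graph with few cycles, and then merge the cycles.

\paragraph{Comparison with literature.}
The proof in \cite{GHT} relies on PDE methods for the quadratic cost. Ours needs no regularity of optimal solutions. The Fourier estimate is a variant of the smoothing inequality of Bobkov and Ledoux \cite{BL}, on which \cite{LY} is based. There, frequencies up to the inverse interpoint distance are needed. Here, the charge lives near a surface, and a fixed number of frequencies suffices.

Several other ingredients are known. The passage to infinite volume follows \cite{HS,LY,HW}, and for transport with $p\ge1$ and $\theta=1$, item 3 is the theorem of \cite{HW}. Setting aside a small proportion of the points to carry a discrepancy is an idea of Goldman and Trevisan \cite{GT24}. The slabs are the laminates familiar from micromagnetics \cite{JK}, and the merging of cycles goes back to Karp \cite{Karp}.

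Upper bounds for general laws, in terms of the constant of the cube, appear in \cite{BB,DSS,GT24,GHT}. We include a proof, along the lines of \cite{BB} in case (a). In case (b), it removes the H\"older continuity assumed in earlier work. For tours with $p\ge d$, the existence of the limit appears to be new even for the uniform law on a cube.

\subsection{Stationary measures in large windows}

The argument uses little about the Poisson process. The next theorem gives a precise form to the expectation expressed in \cite{HW}.

\begin{theorem}\label{t:stat}
Let $d\ge2$ and $p\ge1$. Let $(\mu,\nu)$ be a jointly stationary and ergodic pair of random measures of unit intensity. Assume that:
\begin{itemize}
\item[\textup{(H1)}] each of $\mu$ and $\nu$ has an invariant coupling with $\Leb$ of finite cost;
\item[\textup{(H2)}] the law of $(\mu,\nu)$ is invariant under $x\mapsto-x$, or under the exchange of $\mu$ and $\nu$;
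\item[\textup{(H3)}] for every convex polytope $S$ and every smooth function $g$,
\[
\var\int_{LS}g(x/L)\,(\mu-\nu)(\md x)=o(L^{2d-2}).
\]
\end{itemize}
Then, with $\kappa_L=\mu(Q_L)/\nu(Q_L)$,
\[
L^{-d}\,\W_p^p\big(\mu|_{Q_L},\kappa_L\nu|_{Q_L}\big)\longrightarrow
\gamma(\mu,\nu)=\lim_{R\to\infty}R^{-d}\,\E\Bd_\theta(Q_R)
\quad\text{in probability.}
\]
\end{theorem}

\begin{remark}
In (H3), $o$ cannot be replaced by $O$. The randomly shifted lattice and $\Leb$ satisfy (H1), (H2) and the weaker bound, but their two constants differ, as noted in \cite{HW}.
\end{remark}

\subsection{Examples}

Let $\nu=\Leb$, and let $\mu$ be a simple ergodic point process whose law is invariant under $x\mapsto-x$. Suppose that its reduced pair correlation measure $\mathsf b$ is integrable. The structure factor $\mathsf S=1+\hat{\mathsf b}$ is then bounded and continuous. For bounded, compactly supported $g$,
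\[
\var\int g(x/L)\,\mu(\md x)=\frac{L^d}{(2\pi)^d}\int|\hat g(k)|^2\,\mathsf S(k/L)\,\md k
=L^d\big(\mathsf S(0)\|g\|_2^2+o(1)\big).
\]
So (H3) is automatic for $d\ge3$. For $d=2$, it is equivalent to hyperuniformity, that is, to $\mathsf S(0)=0$.

By \cite{LY}, such a process has an invariant matching with the shifted lattice whose typical length is square integrable, provided that $d\ge3$, or that $d=2$, $\mathsf S(0)=0$ and $\int_{|x|>1}\ln|x|\,|\mathsf b|(\md x)<\infty$. This gives (H1) for $1\le p\le2$. In these cases, Theorem \ref{t:stat} shows that the cost per unit volume in a large window converges. This covers the Ginibre process and the zeros of the planar Gaussian entire function.

\section{Proofs of Theorems \ref{t:main} and \ref{t:stat}}\label{s:proofs}

Sections \ref{s:fourier} and \ref{s:complete} contain deterministic estimates, and Section \ref{s:apriori} gives bounds of the right order for i.i.d.\ points. Section \ref{s:up} passes from windows to the whole space, and Section \ref{s:down} passes back. The theorems are assembled in Section \ref{s:end}. When $p\ge1$, we denote by $q\in(1,\infty]$ the conjugate exponent.

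\subsection{Fourier-analytic bounds for surface charges}\label{s:fourier}

In this subsection $p\ge1$. Let $D$ be a bounded connected Lipschitz domain. If $\Sigma$ is a linear form on the Lipschitz functions on $\bar D$ that vanishes on constants, put
\[
\|\Sigma\|_{-1,p}=\sup\{\Sigma(g):\|\nabla g\|_{L^q(D)}\le1\}.
\]
This applies in particular to signed measures of total mass zero. The next inequality is standard; see \cite{Peyre} for $p=2$.

\begin{lemma}\label{l:peyre}
If $m_0,m_1$ are measures of equal mass on $\bar D$ and $m_1\ge a\Leb|_D$, then
\[
\W_p(m_0,m_1)\le Ca^{-1/q}\|m_0-m_1\|_{-1,p},
\]
where $C$ does not depend on $D$.
\end{lemma}

\begin{proof}
For $p=1$, use Kantorovich duality. For $p>1$, the Hahn--Banach theorem gives a field $j\in L^p(D)$, of norm $\|m_0-m_1\|_{-1,p}$, whose extension by zero has divergence $m_0-m_1$. The measures $m_t=(1-t)m_0+tm_1\ge ta\Leb|_D$ solve the continuity equation with flux $j$. By the Benamou--Brenier bound \cite[Theorem 8.3.1]{AGS}, $\W_p(m_0,m_1)\le C\int_0^1(ta)^{-1/q}\|j\|_p\,\md t$.
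\end{proof}

For a Lipschitz function $g$ on $Q_1$, set
\[
[g]=\|g\|_q^{1/p}\big(\|g\|_q+\|\nabla g\|_q\big)^{1/q}.
\]
For $k\in\{0,1,\dots\}^d$, let $e_k(x)=\prod_i\cos(\pi k_ix_i)$.

\begin{lemma}\label{l:fourier}
Let $\Sigma,\Sigma'$ be linear forms on the Lipschitz functions on $Q_1$ that vanish on constants. Suppose that $|\Sigma(g)|\le A[g]$ for all $g$. Then, for every integer $T\ge1$,
\[
\|\Sigma\|_{-1,p}\le\|\Sigma'\|_{-1,p}+C\sum_{0<|k|_\infty\le T}|(\Sigma-\Sigma')(e_k)|+CA\,T^{-1/(2p)} .
\]
\end{lemma}

\begin{proof}
Let $\|\nabla g\|_q\le1$. Extend $g$ to a function that is even and $2$-periodic in each coordinate. Let $g_T$ be its convolution with the product Fej\'er kernel of order $T$. This kernel is a probability density with first moment at most $CT^{-1/2}$. Hence $\|\nabla g_T\|_q\le1$ and $\|g-g_T\|_q\le CT^{-1/2}$, so that $[g-g_T]\le CT^{-1/(2p)}$. Moreover, $g_T$ is a combination of the $e_k$ with $|k|_\infty\le T$, and its coefficients for $k\ne0$ are bounded by $C$. It remains to write
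\[
\Sigma(g)=\Sigma'(g_T)+(\Sigma-\Sigma')(g_T)+\Sigma(g-g_T).\qedhere
\]
\end{proof}

We call a family of random measures $\rho_L$ on $Q_L$ \emph{spread} if there are variables $A_L=O_P(1)$ such that
\begin{equation}\label{e:spread}
\int|g(x/L)|\,\rho_L(\md x)\le A_L\,L^{d-1}[g]\qquad\text{for all Lipschitz }g.
\end{equation}
We call a family $\sigma_L$ \emph{thin} if $\W_p^p(\sigma_L,\rho_L)=o_P(L^d)$ for some spread family $\rho_L$ with $|\rho_L|=|\sigma_L|$.

Both properties pass to smaller measures and to finite sums, and both force the mass to be $O_P(L^{d-1})$. A uniform measure of mass $O_P(L^{d-1})$ is spread. A more useful criterion is the following.

\begin{lemma}\label{l:lines}
Let $\rho_L$ be random densities supported in $[-L,2L]^d$, and let $e$ be a unit vector. For $w\in e^\perp$, put $h_L(w)=\int_\R\rho_L(w+te)\,\md t$. Fold $\rho_L$ into $Q_L$ by reflections in the faces. If $\E\int h_L^p=O(L^{d-1})$, then the folded measures are spread.
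\end{lemma}

\begin{proof}
Let $G$ be the even periodic extension of $g$, multiplied by a fixed cutoff equal to one on $[-1,2]^d$. Put $G^*(w)=\sup_t|G(w+te)|$. For $q<\infty$, we have $G^*(w)^q\le q\int|G|^{q-1}|\nabla G|(w+te)\,\md t$. H\"older's inequality gives
\begin{equation}\label{e:trace}
\|G^*\|_{L^q(e^\perp)}\le C[g],
\end{equation}
and this is obvious for $q=\infty$. Therefore
\[
\int|G(x/L)|\,\rho_L(x)\,\md x\le\int h_L(w)\,G^*(w/L)\,\md w\le C\|h_L\|_p\,L^{(d-1)/q}\,[g].\qedhere
\]
\end{proof}

\subsection{Completing a partial solution}\label{s:complete}

\begin{lemma}\label{l:complete}
Let $p\ge1$. Let $\mu,\nu,\Lambda$ be measures of mass $n$ on $\bar D$, with $\Lambda\ge a\Leb|_D$. Let $\pi$ be a partial solution for $(\mu,\nu)$, with defects $\sigma^\pm$. Let $\rho^\pm$ be measures on $\bar D$ with the same mass as the defects. For $0<\eps\le2^{-p}$, put
\[
\mathcal E=\eps\big(n+\W_p^p(\nu,\Lambda)\big)+|\sigma^+|
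+\sum_\pm\W_p^p(\sigma^\pm,\rho^\pm)+\eps^{1-p}\|\rho^+-\rho^-\|_{-1,p}^p .
\]
Then there is a coupling $\pi^*$ of $\mu$ and $\nu$ with
\[
c(\pi^*)^{1/p}\le c(\pi)^{1/p}+C\mathcal E^{1/p}.
\]
In the tour problem, $\pi^*$ can be chosen to encode a $2$-regular multigraph with $k(\pi^*)\le k(\pi)+C\mathcal E$. The constant depends on $a$ but not on $D$.
\end{lemma}

\begin{proof}
Add to $\pi$ the identity coupling of $\sigma^+$. This costs nothing, and the result couples $\mu$ with $\tilde\nu=\pi_2+\sigma^+$. We must now move $\tilde\nu$ to $\nu=\pi_2+\sigma^-$. Leave $(1-\eps)\pi_2$ in place, and transport the rest optimally. Its mass is at most $\eps n+|\sigma^+|$, and its cost is $w^p$, where
\[
w=\W_p\big(\eps\tilde\nu+(1-\eps)\sigma^+,\ \eps\nu+(1-\eps)\sigma^-\big).
\]
In particular, $\W_p(\tilde\nu,\Lambda)\le w+\W_p(\nu,\Lambda)$. Pass through the measures $\eps\Lambda+(1-\eps)\rho^\pm$ and apply Lemma \ref{l:peyre}. This gives
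\[
w\le\eps^{1/p}\big(w+2\W_p(\nu,\Lambda)\big)+\sum_\pm\W_p(\sigma^\pm,\rho^\pm)
+C\eps^{-1/q}\|\rho^+-\rho^-\|_{-1,p}.
\]
Since $\eps^{1/p}\le\frac12$, we get $w^p\le C\mathcal E$. The first claim follows from the triangle inequality.

In the tour problem, the augmented measure has $2n$ edges. Give each blue point two slots, and give each edge of $\pi$ its own slot at its blue endpoint. The transport above defines a doubly stochastic matrix between the $2n$ second endpoints and the $2n$ slots. It gives weight at least $1-\eps$ to the own slot of each edge of $\pi$.

Charge an assignment the $p$-th power of its displacement, plus one unless it sends an edge of $\pi$ to its own slot. The matrix has total charge at most $2(w^p+\eps n+|\sigma^+|)$. By Birkhoff's theorem, so does some permutation. This permutation defines $\pi^*$, whose cost is bounded by Minkowski's inequality. Every cycle of $\pi^*$ is a cycle of $\pi$ or contains an edge that was charged the extra unit.
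\end{proof}

\begin{lemma}\label{l:merge}
Let $p>0$ and $\bar p=\max(p,1)$. Let $\pi$ encode a $2$-regular bipartite multigraph on $(\mu,\nu)$ with $k$ cycles, and let $\mathcal T$ be a connected graph on the red points. Then $\mathcal T$ has $k-1$ edges, of lengths $l_i$, such that the optimal tour satisfies
\[
\Cost(\mu,\nu)^{1/\bar p}\le c(\pi)^{1/\bar p}+C\Big(\sum_{i<k}l_i^p\Big)^{1/\bar p}.
\]
\end{lemma}

\begin{proof}
Choose $k-1$ edges of $\mathcal T$ that link the cycles into a tree, and root this tree. At each red point, place the two edge ends of $\pi$ in an upper slot and a lower slot. Treat the links one at a time. For a link $xx'$ with $x$ in the child cycle, exchange the end in the upper slot of $x$ with the end currently in the lower slot of $x'$. Each exchange merges two distinct cycles, so the result is a tour.

An upper slot is used at most once. Hence every end moves along at most two links, and every link moves two ends. Conclude by Minkowski's inequality if $p\ge1$, and by subadditivity of $t\mapsto t^p$ otherwise.
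\end{proof}

\subsection{Bounds of the right order for independent points}\label{s:apriori}

\emph{The case $p<d/2$.} We recall the dyadic bound used in \cite{BB,DSS}. Let $m,m'$ be measures on a cube of side $r$, and let $\mathcal D_j$ be its partition into $2^{jd}$ equal cubes. Pair as much mass as possible inside the cubes of $\mathcal D_J$, then inside those of $\mathcal D_{J-1}$, and so on. Only the difference of the total masses remains unpaired. The cost is at most
\begin{equation}\label{e:dyadic}
Cr^p\Big(2^{-Jp}\sum_{F\in\mathcal D_J}\min\big(m(F),m'(F)\big)
+\sum_{j\le J}2^{-jp}\sum_{F\in\mathcal D_j}|m(F)-m'(F)|\Big).
\end{equation}
Suppose that $m,m'$ are the restrictions to a fixed set of two i.i.d.\ samples, or of a sample and its mean, and let $t$ be their common expected mass. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:cs}
\E\sum_{F\in\mathcal D_j}|m(F)-m'(F)|\le C\,2^{jd/2}\sqrt t .
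\end{equation}
Choosing $2^{Jd}\asymp t$ shows that the expected cost is at most $Cr^pt^{1-p/d}$. For $t<1$, this bound is trivial.

Ordering finitely many points of the cube along a Hilbert curve gives a spanning path with $\sum l^d\le Cr^d$. By H\"older's inequality, any $k$ edges of this path satisfy
\begin{equation}\label{e:hilbert}
\sum l_i^p\le Cr^pk^{1-p/d}.
\end{equation}
To obtain a tour, double a matching and apply Lemma \ref{l:merge}. Thus, in all three problems and for any law on a cube of side $r$,
\begin{equation}\label{e:small}
\E\Cost_n\le Cr^pn^{1-p/d},
\end{equation}
with $C$ independent of the law.

\medskip
\emph{The case $d\ge3$ and $p\ge1$.} Let $\lambda$ be as in case (b) of Theorem \ref{t:main}. Dilate space by $L=n^{1/d}$. Write $D=L\Omega$, and let $\lambda_n$ be the image of $n\lambda$, whose density is $f(\cdot/L)$.

We use the integral representation valid on bounded John domains, and hence on $\Omega$ \cite{ADM}. There is a kernel with $|K(x,y)|\le C|x-y|^{1-d}$ such that, for every Lipschitz $g$, the function $g(x)-\int_DK(x,y)\cdot\nabla g(y)\,\md y$ is constant on $D$. The bound on $K$ is invariant under dilations.

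Let $\mathsf A$ be the operator that spreads a mass at $x$ uniformly on $B(x,1)\cap D$. The volume of this set is bounded below, so $\Lambda=\mathsf A\lambda_n$ has a density bounded below on $D$. For a signed measure $\sigma$, put $j_\sigma(y)=\int K(x,y)\,\mathsf A\sigma(\md x)$. Then
\begin{equation}\label{e:kernel}
|j_{\delta_x}(y)|\le C(1+|x-y|)^{1-d},\qquad
\|\mathsf A\sigma\|_{-1,p}\le\|j_\sigma\|_{L^p(D)}\quad\text{if }\sigma(D)=0 .
\end{equation}

\begin{lemma}\label{l:apriori}
Let $\mu$ be the dilated red sample.
\begin{enumerate}
\item If $\sigma$ is the restriction to a fixed set of a fixed subfamily of the sample, then
$\E\|j_\sigma-\E j_\sigma\|_p^p\le C(n\,\E|\sigma|)^{1/2}$.
\item There is a connected graph $\mathcal T$ on the red points with $\E\sum_{\mathcal T}l^s\le C_sn$ for every $s>0$.
\item We have $\E\W_p^p(\mu,\Lambda)+\W_p^p(\lambda_n,\Lambda)\le Cn$. In all three problems, $n^{p/d-1}\Cost_n$ is bounded in $L^2$.
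\end{enumerate}
\end{lemma}

\begin{proof}
1. Put $Z=j_\sigma-\E j_\sigma$. Since $d\ge3$, the function $(1+|x|)^{1-d}$ is square integrable. So $Z(y)$ is a sum of independent, centred, uniformly bounded vectors with bounded total variance. All its moments are therefore bounded. Also, $\int_D\E|Z|^2\le C\E|\sigma|$. Apply the Cauchy--Schwarz inequality to $|Z|\cdot|Z|^{p-1}$.

2. Take a maximal $1$-separated subset of $D$. For each of its points $z$, let $x(z)$ be the nearest red point. Then $\pr(|x(z)-z|>t)\le e^{-t^d/C}$. Join $x(z)$ to $x(z')$ whenever $|z-z'|\le3$. Join every red point to $x(z)$ for some $z$ within distance one of it. This graph has the required properties.

3. The operator $\mathsf A$ moves mass by at most one. So the first claim follows from Lemma \ref{l:peyre}, \eqref{e:kernel} and item 1. It gives $\E\Cost_n\le Cn^{1-p/d}$ for (M) and (A), and then for (T) by Lemma \ref{l:merge} and item 2. By Jensen's inequality, the square of $n^{p/d-1}\Cost_n$ is at most the corresponding quantity for the exponent $2p$.
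\end{proof}

\subsection{From local to global solutions}\label{s:up}

\begin{proposition}\label{p:up}
Let $p,\theta>0$. Consider the transport problem for a jointly stationary pair of unit intensity, or the tour problem for the Poisson model. Then $R^{-d}\,\E\Bd_\theta(Q_R)\to\gamma(\mu,\nu)$ in $[0,\infty]$.
\end{proposition}

\begin{proof}
Restrict an invariant solution of finite cost to $Q_R\times Q_R$. A cut edge of length $l$ has its inner endpoint within distance $l$ of $\partial Q_R$. Therefore
\[
R^{-d}\,\E\Bd_\theta(Q_R)\le\bar c(\pi)+C\theta\,\E\big[\ell^p\min(1,\ell/R)\big],
\]
which gives the upper bound.

Conversely, suppose that $R^{-d}\,\E\Bd_\theta(Q_R)\to b<\infty$ along a subsequence. Take an independent, uniformly shifted grid of mesh $R$. Choose a minimiser in each of its cubes by the same measurable rule, and let $\pi_R$ be their sum. The triple $(\mu,\nu,\pi_R)$ is stationary, and $\bar c(\pi_R)\le b+o(1)$. Distinguishing points within distance $t$ of the grid from the others shows that the defects have intensity at most $Ct/R+C_{b,\theta}\,t^{-p}$, for every $t$. So this intensity tends to zero.

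The triples are tight for the vague topology. Let $(\mu,\nu,\pi)$ be a limit in law. It is stationary, it satisfies $\pi_1\le\mu$ and $\pi_2\le\nu$, and $\bar c(\pi)\le b$ by Fatou's lemma. The variables $\pi_R\{x\in Q_1,\ \|x-y\|\le t\}$ are bounded by $\mu(Q_1)$, hence uniformly integrable. Their means are at least $1-bt^{-p}-o(1)$. Thus $\pi$ has intensity one, and its marginals are $\mu$ and $\nu$.

In the tour problem, the limiting points are distinct. Under an almost sure representation of the convergence, a cycle of $\pi$ would give a cycle of $\pi_R$ for large $R$. So $\pi$ is an invariant solution, and $\gamma(\mu,\nu)\le b$.
\end{proof}

\subsection{From global to local solutions}\label{s:down}

The following proposition is the main step of the paper.

\begin{proposition}\label{p:down}
Let $p\ge1$, and let $(\mu,\nu)$ satisfy the assumptions of Theorem \ref{t:stat}. Let
\[
\hat\mu_L=\mu|_{Q_L}+\eta_L^+,\qquad \hat\nu_L=\nu|_{Q_L}+\eta_L^-,
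\]
where the $\eta_L^\pm$ are thin and have mass $o_P(L^{d-1})$. Suppose that $|\hat\mu_L|=|\hat\nu_L|$ with probability tending to one. In the tour problem, suppose also that $(\mu,\nu)$ is the Poisson model, and that the points of $\hat\mu_L$ carry a connected graph with $\sum l^{2p}=O_P(L^d)$. Then
\[
\Cost(\hat\mu_L,\hat\nu_L)\le\big(\gamma(\mu,\nu)+o_P(1)\big)L^d .
\]
\end{proposition}

It rests on two lemmas, which we prove afterwards.

\begin{lemma}\label{l:cut}
Assume \textup{(H1)}. Let $\pi$ be an invariant coupling of finite cost, and let $S\subset Q_1$ be a convex polytope. Let $\sigma_L^\pm$ be the defects of $\pi|_{LS\times LS}$ as a partial solution for $(\mu|_{LS},\nu|_{LS})$.
\begin{enumerate}
\item The measures $\sigma^\pm_L$ are thin. If $\nu=\Leb$, then $\sigma_L^-$ is spread.
\item If $\pi$ is ergodic and \textup{(H3)} holds, then for every smooth $g$,
\[
L^{1-d}\int g(x/L)\,(\sigma_L^+-\sigma_L^-)(\md x)\longrightarrow\int_Sv(\pi)\cdot\nabla g
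\quad\text{in probability.}
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:back}
Assume \textup{(H1)}, and let $\nu$ be ergodic. Let $u_L$ be the uniform measure on $Q_L$ of mass $\nu(Q_L)$. Then $\W_p^p(\nu|_{Q_L},u_L)=O_P(L^d)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:down}]
We may assume that $\gamma(\mu,\nu)<\infty$. Fix $\delta>0$.

\medskip
\noindent\underline{First step: two solutions with opposite drifts.}
Take an invariant solution of cost less than $\gamma(\mu,\nu)+\delta$, and decompose its law into ergodic components. Since $(\mu,\nu)$ is ergodic, almost every component has marginals with the law of $(\mu,\nu)$. So there is an ergodic invariant solution $\pi^+$ of cost less than $\gamma(\mu,\nu)+\delta$. Let $v$ be its drift.

The symmetry in (H2) turns $\pi^+$ into an ergodic invariant solution $\pi^-$ with the same cost and with drift $-v$. We realise both over the same pair $(\mu,\nu)$, by sampling each from its conditional law given its marginals.

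\medskip
\noindent\underline{Second step: a laminate.}
Choose a unit vector $e$ orthogonal to $v$, which is possible as $d\ge2$. For an integer $m$, cut $Q_1$ into the slabs
\[
S_i=Q_1\cap\{i/m\le e\cdot x<(i+1)/m\}.
\]
Put $V_m=(-1)^iv$ on $S_i$. Since $v\cdot e=0$, the divergence theorem gives
\[
\Sigma^{(m)}(g):=\int_{Q_1}V_m\cdot\nabla g=\int_{\partial Q_1}g\;V_m\cdot\mathbf n,
\]
where $\mathbf n$ is the outer normal. By \eqref{e:trace}, the boundary integral is at most $C|v|\,[g]$ in absolute value, uniformly in $m$. Also $\Sigma^{(m)}(e_k)\to0$ for each $k$, because $V_m\to0$ weakly. Lemma \ref{l:fourier} with $\Sigma'=0$ yields
\begin{equation}\label{e:laminate}
\|\Sigma^{(m)}\|_{-1,p}\longrightarrow0\qquad(m\to\infty).
\end{equation}

Let $\pi_L$ consist, for each $i$, of the edges with both endpoints in $LS_i$, taken from $\pi^+$ for even $i$ and from $\pi^-$ for odd $i$. This is a partial solution for $(\hat\mu_L,\hat\nu_L)$, and it has no cycle in the tour problem. For fixed $m$, the ergodic theorem applied in each slab gives
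\begin{equation}\label{e:bulk}
c(\pi_L)\le\big(\gamma(\mu,\nu)+\delta+o_P(1)\big)L^d .
\end{equation}

\medskip
\noindent\underline{Third step: the charge of the defects is small.}
Keep $m$ fixed. The defects $\sigma^\pm_L$ of $\pi_L$ are the sums of $\eta_L^\pm$ and of the defects in the slabs. By Lemma \ref{l:cut}, they are thin. Let $\rho_L^\pm$ be the corresponding spread measures, and put
\[
\Sigma_L(g)=L^{1-d}\int g(x/L)\,(\rho_L^+-\rho_L^-)(\md x).
\]
H\"older's inequality gives $\W_1(\sigma_L^\pm,\rho_L^\pm)\le|\sigma_L^\pm|^{1/q}\,\W_p(\sigma_L^\pm,\rho_L^\pm)=o_P(L^d)$. For fixed smooth $g$, replacing $\rho_L^\pm$ by $\sigma_L^\pm$ therefore changes $\Sigma_L(g)$ by $o_P(1)$. The measures $\eta_L^\pm$ also contribute $o_P(1)$. Summing item 2 of Lemma \ref{l:cut} over the slabs, we find that $\Sigma_L(e_k)\to\Sigma^{(m)}(e_k)$ in probability, for every $k$.

Now apply Lemma \ref{l:fourier} with $A=O_P(1)$, and let first $L$ and then $T$ tend to infinity. After scaling back to $Q_L$, we obtain
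\begin{equation}\label{e:charge}
L^{-d/p}\,\|\rho_L^+-\rho_L^-\|_{-1,p}=\|\Sigma_L\|_{-1,p}\le\|\Sigma^{(m)}\|_{-1,p}+o_P(1).
\end{equation}

\medskip
\noindent\underline{Fourth step: completion.}
Apply Lemma \ref{l:complete} with $\Lambda=u_L+\eta_L^-$. With probability tending to one, we may take $a=\frac12$. By Lemma \ref{l:back} and \eqref{e:charge},
\[
L^{-d}\mathcal E\le\eps A'_L+\eps^{1-p}\|\Sigma^{(m)}\|_{-1,p}^p+o_P(1),
\]
where $A'_L=O_P(1)$ depends on neither $\eps$ nor $m$. Choose $\eps$ small, then $m$ large using \eqref{e:laminate}, and then $L$ large. This makes $L^{-d}\mathcal E$ arbitrarily small with probability arbitrarily close to one. Since $\delta$ is arbitrary in \eqref{e:bulk}, the claim follows for transport.

In the tour problem, the completed multigraph has at most $C\mathcal E$ cycles. By the Cauchy--Schwarz inequality, the links in Lemma \ref{l:merge} satisfy $\sum l_i^p\le\mathcal E^{1/2}\,O_P(L^{d/2})$. The claim follows in the same way.
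\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cut}]
1. It suffices to treat $\sigma^+_L$, as the two colours play the same role. Take an invariant coupling of $\mu$ and $\Leb$ of finite cost, conditionally independent of $\pi$ given $\mu$. Gluing it to $\pi$ along $\mu$ gives an invariant random measure on triples $(x,y,z)$, whose $(x,y)$-marginal is $\pi$ and whose $z$-marginal is $\Leb$. Put $l=|x-y|+|x-z|$, and let $\bar\ell$ be the typical value of $l$. Then $\E\bar\ell^p<\infty$, and the law of $\bar\ell$ is the same as seen from $x$ or from $z$.

Let $H$ be the hyperplane of a face of $S$, with unit normal $e$. Consider the triples such that $x\in LS$ and $y$ lies on the other side of $LH$. As $S$ has finitely many faces, it is enough to show that their $x$-marginal is thin. For these triples, both $x$ and $z$ lie within distance $l$ of $LH$.

The triples with $|x-z|>L$ have expected mass at most $L^d\,\pr(\bar\ell>L)=o(L^{d-p})$. We spread this mass uniformly on $Q_L$, at expected cost $o(L^d)$.

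For the other triples, we move $x$ to $z$ and fold into $Q_L$. Folding does not increase the Euclidean distance to $x$. So the expected cost is at most
\[
CL^d\,\E\big[\bar\ell^p\min(1,\bar\ell/L)\big]=o(L^d).
\]
Before folding, the moved mass has a density $\rho$ supported in $[-L,2L]^d$, with
\[
0\le\rho\le1,\qquad \E\rho(z)\le\pr\big(\bar\ell\ge\dist(z,LH)\big).
\]
For $w\in LH$, let $h(w)=\int\rho(w+te)\,\md t$. Among functions of $t$ with values in $[0,1]$ and integral $h$, the integral against $|t|^{p-1}$ is smallest for the indicator of $[-h/2,h/2]$. Hence
\[
h(w)^p\le p\,2^{p-1}\int_\R|t|^{p-1}\rho(w+te)\,\md t .
\]
Taking expectations and integrating over $w$, we get
\[
\E\int h^p\le CL^{d-1}\int_0^\infty t^{p-1}\,\pr(\bar\ell\ge t)\,\md t\le CL^{d-1}\,\E\bar\ell^p .
\]
Lemma \ref{l:lines} concludes the proof. If the measure in question is $\Leb$, we take $z=x$, and nothing is moved.

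\medskip
2. By the definition of the defects,
\[
\int g(x/L)\,\md(\sigma_L^+-\sigma_L^-)=\int_{LS}g(x/L)\,\md(\mu-\nu)
+\int_{LS\times LS}\big(g(y/L)-g(x/L)\big)\,\md\pi .
\]
The first term on the right is centred, and it is $o_P(L^{d-1})$ by (H3). In the second term, replace the integrand by $L^{-1}\nabla g(x/L)\cdot(y-x)$, and then drop the condition $y\in LS$. Each change has expected size at most
\[
C_gL^{d-1}\,\E[\ell\min(1,\ell/L)]=o(L^{d-1}).
\]
Finally, $B\mapsto\int_{B\times\R^d}(y-x)\,\md\pi$ is a stationary ergodic vector measure, with integrable variation and mean $v(\pi)\Leb$. The mean ergodic theorem gives
\[
L^{-d}\int_{LS\times\R^d}\nabla g(x/L)\cdot(y-x)\,\md\pi\longrightarrow\int_Sv(\pi)\cdot\nabla g .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:back}]
Restrict to $Q_L\times Q_L$ an invariant coupling of $\nu$ and $\Leb$ of finite cost. By item 1 of Lemma \ref{l:cut}, the defect of $\nu$ can be moved to a spread measure $\rho$ at cost $o_P(L^d)$, and the defect $\sigma$ of $\Leb$ is itself spread. So the measure $m=\Leb|_{Q_L}-\sigma+\rho$ satisfies $\W_p^p(\nu|_{Q_L},m)=O_P(L^d)$.

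To compute $\|m-u_L\|_{-1,p}$, it suffices to use test functions of mean zero. Then \eqref{e:spread} and the Poincar\'e inequality give $\|m-u_L\|_{-1,p}=O_P(L^{d/p})$. The density of $u_L$ tends to one in probability, so Lemma \ref{l:peyre} concludes the proof.
\end{proof}

\subsection{Conclusion of the proofs}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:stat}]
By (H3), $\kappa_L=1+o_P(1/L)$. If $\kappa_L\ge1$, take $\eta_L^+=0$ and $\eta_L^-=(\kappa_L-1)\nu|_{Q_L}$. Otherwise, take $\eta_L^+=(\kappa_L^{-1}-1)\mu|_{Q_L}$ and $\eta_L^-=0$. These measures are thin by Lemma \ref{l:back}. Proposition \ref{p:down} gives the upper bound.

For the lower bound, apply \eqref{e:super} to a grid of mesh $R$ and average over its shifts. By the Lipschitz property of $\Bd$,
\[
\W_p^p\big(\mu|_{Q_L},\kappa_L\nu|_{Q_L}\big)\ge
R^{-d}\int_{Q_{L-R}}\Bd(x+Q_R)\,\md x-CR^p\,|\kappa_L-1|\,\nu(Q_L).
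\]
By the ergodic theorem, the right side divided by $L^d$ tends in probability to $R^{-d}\,\E\Bd(Q_R)$. Let $R\to\infty$ and use Proposition \ref{p:up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Item 3 is Proposition \ref{p:up}. We have $\gamma>0$, because a red point must travel at least to the nearest blue point or, in problem (A), be spread over a unit volume.

\medskip
\noindent\underline{First step: the lower bound.}
Dilate space by $L=n^{1/d}$, so that the cost becomes $n^{p/d}\Cost_n$. Let $\lambda_n$ be the image of $n\lambda$. Take the grid of mesh $R$, and let $Q_n(x)$ be its cube containing $Lx$. By the Lebesgue differentiation theorem, for almost every $x$, the total variation of $\lambda_n-f(x)\Leb$ on $Q_n(x)$ tends to zero. Consequently,
\begin{equation}\label{e:blowup}
\begin{gathered}
\text{the data in $Q_n(x)$, translated to $Q_R$, converge in total variation}\\
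\text{to the Poisson model of intensity $f(x)$.}
\end{gathered}
\end{equation}

For $M>0$, let $Z_n=\sum_Q\min(\Bd(Q),M)$. By \eqref{e:super}, $n^{p/d}\Cost_n\ge Z_n-M$. Moving one sample point changes $Z_n$ by at most $2M$. So $Z_n-\E Z_n=o(n)$ almost surely, by the bounded differences inequality. Now \eqref{e:blowup} and Fatou's lemma give, after letting $M\to\infty$,
\[
\liminf_n n^{p/d-1}\Cost_n\ge\int_{\{f>0\}}R^{-d}\,\E_{f(x)}\Bd(Q_R)\,\md x\qquad\text{a.s.}
\]
Here $\E_t$ refers to the Poisson model of intensity $t$. By scaling and item 3, the integrand tends to $\gamma f(x)^{1-p/d}$ as $R\to\infty$. Fatou's lemma proves item 1.

Applied to the uniform law, and combined with \eqref{e:small} or Lemma \ref{l:apriori}, item 1 shows that $\gamma<\infty$. In particular, the Poisson model satisfies (H1) when $d\ge3$. It is also ergodic and satisfies (H2), and (H3) holds because $d<2d-2$.

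\medskip
\noindent\underline{Second step: the uniform law on a cube.}
Let $c_n=\E\Cost_n$ for the uniform law on $Q_1$. We claim that
\begin{equation}\label{e:cube}
\limsup_n n^{p/d-1}c_n\le\gamma .
\end{equation}
Fix $\alpha$ with $d/2<\alpha<d-\min(p,1)$. In this step only, define $L$ by $n=L^d+L^\alpha$. Outside an event whose probability is smaller than any power of $1/n$, each measure of the Poisson model has mass between $n-2L^\alpha$ and $n$ in $Q_L$. Complete each Poisson process to $n$ points by adding independent uniform points. In problem (A), complete $\Leb|_{Q_L}$ by a uniform measure. This realises the problem of size $n$ in $Q_L$. On the exceptional event, we bound its cost by $CnL^p$.

Suppose first that $p\ge1$. The added points are thin. Indeed, spread each one over its cell in a grid of mesh $L/\lceil L\rceil$. Given the number of added points, the mass of a column of cells is binomial with bounded mean, so Lemma \ref{l:lines} applies. Proposition \ref{p:down}, with item 2 of Lemma \ref{l:apriori} for tours, gives $n^{p/d-1}\Cost_n\le\gamma+o_P(1)$. The $L^2$ bound in Lemma \ref{l:apriori} then gives \eqref{e:cube}.

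Suppose next that $p<1$. Restrict an invariant solution $\pi$ of finite cost to $Q_L\times Q_L$. Including the added mass, the defects have expected mass at most
\[
CL^d\,\E\min(1,\ell/L)+2L^\alpha=o(L^{d-p}).
\]
Complete the solution arbitrarily and, for tours, merge the cycles by Lemma \ref{l:merge}. The extra cost is at most $CL^p$ times the mass of the defects. The expected total is therefore at most $(\bar c(\pi)+o(1))L^d$, which proves \eqref{e:cube}.

\medskip
\noindent\underline{Third step: local solutions.}
Return to the setting of the first step. In a grid cube $Q$, let $N_Q$ and $N_Q'$ be the masses of the two measures, and put $\Delta_Q=N_Q-N'_Q$. In problems (M) and (T), keep the first $\min(N_Q,N_Q')$ points of each colour. In problem (A), scale the heavier measure down to the mass of the lighter one. Solve the problem optimally for the retained data, and let $\Cost_Q$ be the cost.

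Since $\Cost_Q\le CR^pN_Q$, it follows from \eqref{e:blowup} that $R^{-d}\,\E\Cost_{Q_n(x)}\to\Psi_R(f(x))$ for almost every $x$. Here $\Psi_R(t)$ is the same quantity in the Poisson model of intensity $t$, and $\Psi_R(0)=0$. Conditioning on the masses and using \eqref{e:cube}, we obtain
\[
\limsup_{R\to\infty}\Psi_R(t)\le\gamma\,t^{1-p/d}\qquad(t>0).
\]

Both limits can be integrated in $x$. In case (b), bounded convergence applies. In case (a), \eqref{e:small} gives
\[
R^{-d}\,\E\Cost_Q\le C\big(R^{-d}\lambda_n(Q)\big)^{1-p/d},\qquad \Psi_R(t)\le Ct^{1-p/d}.
\]
The first bound gives uniform integrability on bounded sets. The second gives domination, as the moment condition and H\"older's inequality imply $I(\lambda)<\infty$. In both cases, if we sum over grid cubes contained in the dilate of a fixed bounded set,
\begin{equation}\label{e:local}
\limsup_{R\to\infty}\ \limsup_{n\to\infty}\ \frac1n\sum_Q\E\Cost_Q\le\gamma I(\lambda).
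\end{equation}
The same holds if the samples have Poisson sizes with mean $n-o(n)$.

\medskip
\noindent\underline{Fourth step: the upper bound in case (a).}
Fix $M\ge1$. Let $U$ be the cube centred at the origin with side $r=2^JR\in[2ML,4ML)$. Use the local solutions in the grid cubes of $U$. In each of them, one of the two defects vanishes. Over any union of them, the difference of the defects has the same total as the difference of the data. By \eqref{e:dyadic} and \eqref{e:cs}, pairing the defects in $U$ has expected cost at most
\[
Cr^p\sum_{j\le J}2^{j(d/2-p)}\sqrt n\le C_M\,R^{p-d/2}\,n .
\]
An expected mass at most $C\sqrt n$ remains in $U$.

For $i\ge1$, the shell $2^iU\setminus2^{i-1}U$ has expected mass $t_i\le Cn(2^iM)^{-s}$. Pairing inside this shell costs at most $C(2^ir)^pt_i^{1-p/d}$ on average. It leaves an expected mass at most $2\min(t_i,\sqrt{t_i})\le2t_i^{1-p/d}$. Pair all the remaining mass arbitrarily, using $\|x-y\|^p\le C(|x|^p+|y|^p)$. These operations have total expected cost at most
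\[
Cr^p\sqrt n+C\sum_{i\ge1}(2^ir)^p\,t_i^{1-p/d}\le o(n)+Cn\,\delta_M,
\qquad \delta_M=M^{p-s(1-p/d)} .
\]
Our assumption on $s$ says that $\delta_M\to0$ as $M\to\infty$.

For tours, double the new edges. The resulting multigraph has on average at most $C_MR^{-d/2}n+CM^{-s}n$ cycles. Apply Lemma \ref{l:merge} with the following graph: a Hilbert path in $U$ and in each shell, and one edge from each occupied shell to the previous occupied region. By \eqref{e:hilbert},
\[
\E\sum l_i^p\le C_M\,R^{-(d-p)/2}\,n+Cn\,\delta_M .
\]
Let $n$, then $R$, then $M$ tend to infinity. With \eqref{e:local}, this proves
\begin{equation}\label{e:upper}
\limsup_n n^{p/d-1}\,\E\Cost_n\le\gamma I(\lambda).
\end{equation}

\medskip
\noindent\underline{Fifth step: the upper bound in case (b).}
We may assume that $p\ge1$, since case (a) covers the other exponents. We use the notation of Lemma \ref{l:apriori}. Let $N,N'$ be independent Poisson variables of mean $n'=n-n^{2/3}$. As in the second step, the event $\max(N,N')>n$ can be ignored. Use the local solutions for the first $N$ red and the first $N'$ blue points, in all grid cubes contained in $D$. In problem (A), put $N'=n'$, and use $(n'/n)\lambda_n$ in place of the blue points.

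This gives a partial solution for the full data, with $\E|\sigma^+|\le CR^{-d/2}n+o(n)$. Write
\[
\sigma^+-\sigma^-=\sum_Q\sigma_Q+\sigma',
\]
where $\sigma_Q$ is the signed defect of the local solution in $Q$.

The $\sigma_Q$ are independent. They are centred, because $\E[\sigma_Q\mid N_Q,N_Q']=\Delta_Q\,\lambda_n|_Q/\lambda_n(Q)$. Put $u=\max(p,2)$, and note that $\E|\Delta_Q|^u\le CR^{ud/2}$. If $\dist(y,Q)\ge R$, then \eqref{e:kernel} gives
\[
|j_{\sigma_Q}(y)|\le C|\Delta_Q|\dist(y,Q)^{1-d}.
\]
There are boundedly many other cubes. For these, given the masses, $|j_{\sigma_Q}(y)|$ is bounded by a sum of independent variables in $[0,C]$ whose total mean is at most $C|\Delta_Q|R^{1-d}$. Hence $\E|j_{\sigma_Q}(y)|^u\le CR^{1-d/2}$. The Marcinkiewicz--Zygmund inequality yields
\[
\Big(\E\Big|\sum_Qj_{\sigma_Q}(y)\Big|^u\Big)^{2/u}
\le C\sum_Q\big(\E|j_{\sigma_Q}(y)|^u\big)^{2/u}\le CR^{(2-d)/u},
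\]
uniformly in $y$ and $n$.

The measure $\sigma'$ consists of the data outside the cubes and of the points with indices beyond $N$ or $N'$. Their expected mass is $o(n)$. Conditionally on $N$ and $N'$, item 1 of Lemma \ref{l:apriori} applies to each of these families. The conditional mean of $\sigma'$ has density at most $C|N-N'|/n$ in absolute value. Its field is thus at most $CL|N-N'|/n$, which is $O(L^{1-d/2})$ in every moment. Therefore $\E\|j_{\sigma'}\|_p^p=o(n)$.

Apply Lemma \ref{l:complete} with $\Lambda=\mathsf A\lambda_n$ and $\rho^\pm=\mathsf A\sigma^\pm$. By \eqref{e:kernel} and Lemma \ref{l:apriori},
\[
\limsup_n\frac{\E\mathcal E}{n}\le C\big(\eps+R^{-d/2}+\eps^{1-p}R^{p(2-d)/(2u)}\big).
\]
For tours, the completed multigraph has $k\le CR^{-d}n+C\mathcal E$ cycles. By item 2 of Lemma \ref{l:apriori}, the links in Lemma \ref{l:merge} satisfy $\E\sum l_i^p\le C(n\,\E k)^{1/2}$. Let $n\to\infty$, then $R\to\infty$, then $\eps\to0$. Minkowski's inequality and \eqref{e:local} give \eqref{e:upper}.

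\medskip
\noindent\underline{Sixth step: modes of convergence.}
Put $\xi_n=n^{p/d-1}\Cost_n$ and $\xi=\gamma I(\lambda)$. Then
\[
\E|\xi_n-\xi|=\E\xi_n-\xi+2\,\E(\xi-\xi_n)_+ .
\]
This tends to zero, by \eqref{e:upper}, item 1 and dominated convergence. If $\lambda$ has bounded support, moving one point changes $\Cost_n$ by at most a constant. The bounded differences inequality gives
\[
\pr\big(|\xi_n-\E\xi_n|>t\big)\le2\exp\big(-t^2n^{1-2p/d}/C\big).
\]
This is summable when $p<d/2$, and almost sure convergence follows.
\end{proof}

\end{document}
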